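\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}

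\begin{document}

\title[Almost Ricci-flat spheres]{Almost Ricci-flat spheres and a converse to the Hitchin--Thorpe inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed manifold is almost Ricci-flat if it carries metrics for which $|\Ric|\cdot\diam^2$ is arbitrarily small. We prove that the standard sphere $S^n$ is almost Ricci-flat for every $n\geq4$.

We also obtain two classification theorems for closed simply connected smooth $4$-manifolds, up to homeomorphism. A spin manifold is almost Ricci-flat exactly when its signature is $0$ or $\pm16$. An arbitrary one collapses with bounded Ricci curvature and bounded diameter exactly when it satisfies the Hitchin--Thorpe inequality. In particular, there are simply connected almost Ricci-flat manifolds with no metric of non-negative scalar curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

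By the almost flat manifold theorem of Gromov \cite{Gr} and Ruh \cite{Ruh}, a closed manifold admits metrics with $|\sec|\cdot\diam^2$ arbitrarily small if and only if it is an infranilmanifold. This paper is about the corresponding question for the Ricci tensor.

\begin{definition}
A closed smooth manifold is \emph{almost Ricci-flat} if for every $\eps>0$ it has a metric with $|\Ric|\cdot\diam^2\leq\eps$. It has \emph{almost non-negative Ricci curvature} if for every $\eps>0$ it has a metric with $\Ric\cdot\diam^2\geq-\eps$.
\end{definition}

Such manifolds have virtually nilpotent fundamental groups \cite{KW}, and much more is known under a volume assumption. If $\Ric\geq-(n-1)$, the diameter is small, and unit balls in the universal cover have a definite volume, then the manifold is again an infranilmanifold, by Huang--Kong--Rong--Xu \cite{HKRX} (see also Naber--Zhang \cite{NZ}). Qian \cite{Q} extended this rigidity to almost homogeneous spaces, and proved that a non-collapsed, almost homogeneous, almost Einstein manifold has small curvature in $L^p$. In dimension four, Kapovitch--Lott \cite{KL} showed that a spin manifold of non-zero signature which is almost Ricci-flat with $\vol/\diam^4$ bounded below admits a Ricci-flat metric.

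Without a volume assumption the picture is far less clear. Anderson \cite{An} used the Riemannian Schwarzschild metric to perform surgery on the circle factor of $N\times S^1$, with $N$ Ricci-flat. This gives almost Ricci-flat manifolds with the fundamental group of $N$. Brendle--Kapouleas \cite{BK} studied an almost Ricci-flat variant of the Kummer construction, and Lott \cite{Lo} described the collapsed limits of almost Ricci-flat $4$-manifolds. All these examples keep a good deal of the topology of the Ricci-flat space they start from. As far as we know, it has remained undecided whether a sphere of dimension at least four can be almost Ricci-flat. Our first theorem settles this in every dimension.

Let $\orb$ be the flat $3$-orbifold with underlying space $S^3$ whose singular set is the figure-eight knot, with cone angle $2\pi/3$.

\begin{theorem}\label{thm-sphere}
For $n\geq2$, the standard sphere $S^n$ is almost Ricci-flat if and only if $n\geq4$. More precisely, for any $n\geq4$, $j\geq0$ and $\eps>0$ there is a smooth metric $g$ on $S^n$ with
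\[
d_{GH}\big((S^n,g),\orb\big)\leq\eps\qquad\text{and}\qquad|\nabla^i\Ric_g|\leq\eps\quad\text{for }0\leq i\leq j.
\]
\end{theorem}

This does not decide whether $S^n$ has a Ricci-flat metric. It does show that no argument which tolerates a small error in the equation $\Ric=0$ at unit diameter can rule one out.

In dimension four we can treat all simply connected spin manifolds. We write $\chi$ for the Euler characteristic, $\tau$ for the signature, and $kM$ for the connected sum of $k$ copies of $M$, with $0M=S^4$.

\begin{theorem}\label{thm-spin}
For a closed simply connected smooth spin $4$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is homeomorphic to an almost Ricci-flat manifold;
\item $M$ is homeomorphic to a manifold of almost non-negative Ricci curvature;
\item $|\tau(M)|\leq16$.
\end{enumerate}
Moreover, $k(S^2\times S^2)$ and $K3\,\#\,k(S^2\times S^2)$, with their standard smooth structures, are almost Ricci-flat for all $k\geq0$.
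\end{theorem}

The implication (2)$\Rightarrow$(3) is the bound of Gallot and Gromov on the $\hat A$-genus (see \cite{Ga,Be}). What is new is that it is the only obstruction. In particular, the theorem of Kapovitch--Lott fails without its volume assumption.

\begin{corollary}\label{cor-scalar}
For every $k\geq1$, the simply connected manifold $K3\,\#\,k(S^2\times S^2)$ is almost Ricci-flat, but it has no metric of non-negative scalar curvature.
\end{corollary}

An almost Ricci-flat manifold collapses to a point with bounded Ricci curvature. One may also ask which manifolds collapse with bounded Ricci curvature at all. With bounded sectional curvature no simply connected $4$-manifold does, because $\chi>0$. LeBrun \cite{Le1,Le2} showed that minimal elliptic surfaces do collapse with bounded Ricci curvature, and found Seiberg--Witten obstructions for other manifolds. We prove that the only restriction on the homeomorphism type is the inequality of Hitchin and Thorpe \cite{Hi}.

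\begin{theorem}\label{thm-HT}
For a closed simply connected smooth $4$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item $2\chi(M)\geq3|\tau(M)|$;
\item $M$ is homeomorphic to a smooth manifold that has metrics $g_i$ with $|\Ric_{g_i}|\leq1$, $\sup_i\diam(g_i)<\infty$ and $\vol(g_i)\to0$;
\item $M$ is homeomorphic to a smooth manifold on which $\inf_g\int|\Ric_g|^2\,d\!\vol_g=0$.
\end{enumerate}
Moreover, the manifold in (2) can be taken to be a standard connected sum $p\CP\,\#\,q\CPb$ or $mK3\,\#\,k(S^2\times S^2)$.
\end{theorem}

Homeomorphism cannot be replaced by diffeomorphism here. The quintic surface satisfies (1), but $\int\scal^2$ has a positive lower bound on it \cite{Le1}.

For almost Ricci-flatness in the non-spin case we do not obtain a full classification. The condition $|\tau|\leq\frac23\chi$ is necessary by Theorem \ref{thm-HT}, and it is not sufficient (Remark \ref{rem-boundary}). We prove the following sufficient condition.

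\begin{theorem}\label{thm-nonspin}
A closed simply connected smooth non-spin $4$-manifold with $b_2\geq2$ and $|\tau|\leq\frac35\chi$ is homeomorphic to an almost Ricci-flat manifold. If $p\leq q\leq4p$, then the standard $p\CP\,\#\,q\CPb$ is almost Ricci-flat.
\end{theorem}

\begin{corollary}\label{cor-higher}
The following manifolds are almost Ricci-flat:
\begin{enumerate}
\item connected sums of copies of $S^2\times S^{n-2}$, for $n\geq4$;
\item the products $S^p\times S^q$, for $p,q\geq2$;
\item all closed simply connected $5$-manifolds with torsion-free second homology.
\end{enumerate}
\end{corollary}

The analytic principle behind the proofs is Anderson's \cite{An}. A Ricci-flat space with a circle of length $2\pi L$ at infinity is $O(L)$-close to flat at unit distance from its core, so it can be cut off there at a small cost. We combine this principle with two observations.

First, surgery on a regular fibre of a flat Seifert $4$-manifold always leaves an infinite fundamental group. The Riemannian Kerr metric has a screw motion at infinity, and so it permits surgery on an \emph{exceptional} fibre. A single such surgery turns a suitable flat manifold into $S^4$. The relation of that flat manifold to the $3$-twist spin of the figure-eight knot is known in knot theory \cite{Hil}.

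Second, since we do not solve the Einstein equation exactly, gravitational instantons of both orientations can be used together, and no balancing of masses or forces is needed. Only the Euler numbers of their circle fibrations have to cancel. Taub--NUT spaces were inserted in circle fibrations over a flat base by Foscolo \cite{Fo}, in the hyperk\"ahler setting. Eguchi--Hanson spaces of both orientations appear in \cite{BK}. The Kummer-type collapse used in Proposition \ref{prop-bounded} goes back to LeBrun \cite{Le1,Le3}.

Section \ref{sec-prelim} collects the model metrics and the topological results we use. Theorem \ref{thm-sphere} is proved in Section \ref{sec-sphere}. Section \ref{sec-caps} develops surgery on collapsing $4$-manifolds, and Section \ref{sec-class} applies it to prove the remaining statements.

\section{Preliminaries}\label{sec-prelim}

Throughout, $S^1=\R/2\pi\Z$ has coordinate $\theta$. On $\R^d$ we write $r=|x|$, and $B^d(\rho)$ is the closed ball of radius $\rho$.

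\subsection{Ricci-flat metrics with a circle at infinity}\label{subsec-models}
We use four classical families of complete Ricci-flat metrics \cite{An,GH1,GH2,Pa}. Each depends on a parameter $L>0$.

The \emph{Schwarzschild metric} on $\R^2\times S^{d-1}$, $d\geq3$, is
\begin{equation}\label{eq-schw}
U^{-1}dr^2+r^2g_{S^{d-1}}+L^2U\,d\theta^2,\qquad U=1-(r_0/r)^{d-2},\quad r\geq r_0=\tfrac{d-2}{2}L.
\end{equation}

Let $\omega$ be the pull-back to $\R^3\setminus\{0\}$ of the area form of the unit sphere. Let $\eta_k$ be a connection form with $d\eta_k=\frac k2\omega$ on the circle bundle of Euler number $k$ over $\R^3\setminus\{0\}$. For $k\neq0$, the \emph{Taub--NUT metric of charge $k$} is
\begin{equation}\label{eq-TN}
V|dx|^2+L^2V^{-1}\eta_k^2,\qquad V=1+\frac{|k|L}{2r}.
\end{equation}
It is completed by one point over $x=0$. Near that point the space is $\C^2/\Z_{|k|}$, where both $\Z_{|k|}$ and the circle act by scalars. It is smooth for $k=\pm1$.

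The \emph{Taub-bolt metric of charge $\pm1$} is
\begin{equation}\label{eq-TB}
U^{-1}dr^2+\Big(r^2-\frac{L^2}{16}\Big)g_{S^2}+L^2U\eta_{\pm1}^2,\qquad U=\frac{(r-L/2)(r-L/8)}{r^2-L^2/16},\quad r\geq\frac L2.
\end{equation}
It is smooth on the plane bundle of Euler number $\pm1$ over $S^2$.

Finally, let $(\vartheta,\varphi)$ be spherical coordinates, and put $\sigma=\sin^2\vartheta\,d\varphi$, a smooth $1$-form on $S^2$. The \emph{Riemannian Kerr metric} with parameters $m,a>0$ is
\begin{equation}\label{eq-kerr}
\frac{\Sigma}{\Delta}dr^2+\Sigma\,g_{S^2}-a^2\sigma^2+dt^2-\frac{2mr}{\Sigma}(dt+a\sigma)^2,
\end{equation}
where $\Sigma=r^2-a^2\cos^2\vartheta$, $\Delta=r^2-2mr-a^2$ and $r\geq r_+=m+\sqrt{m^2+a^2}$. Put
\[
\kappa=\frac{\sqrt{m^2+a^2}}{2mr_+},\qquad\Omega=\frac{a}{2mr_+}.
\]
The metric is smooth on $\R^2\times S^2$, where $\kappa t$ is the polar angle of $\R^2$ and $\varphi-\Omega t$ is the azimuth of $S^2$. Equivalently, $(t,\varphi)$ is identified with $(t,\varphi+2\pi)$ and with $(t+2\pi/\kappa,\varphi+2\pi\Omega/\kappa)$. We always take
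\[
a=\frac{L}{16+12\sqrt2},\qquad m=2\sqrt2\,a.
\]
Then $\kappa=3/L$ and $\Omega=1/L$. Hence the region $\{r>r_+\}$ is the quotient of $(\R^3\setminus B^3(r_+))\times\R$ by the screw motion
\begin{equation}\label{eq-screw}
(\varphi,t)\longmapsto(\varphi+2\pi/3,\ t+2\pi L/3).
\end{equation}

In each of the four families, the metric with parameter $L$ is isometric to $L^2$ times the metric with parameter $1$. It follows from the formulas that, for $L/\rho$ small,
\begin{equation}\label{eq-size}
\diam\{r\leq\rho\}\leq C\rho,\qquad\vol\{r\leq\rho\}\leq CL\rho^{d},
\end{equation}
where $d+1$ is the dimension and $C$ depends only on the family.

We shall also use the following elementary fact.

\begin{lemma}\label{lem-bundle}
Let $\eta$ be a fixed connection form on a principal circle bundle over a compact manifold, possibly with boundary. Suppose that metrics $h_L$ and functions $u_L$ on the base converge smoothly to $h$ and $1$ as $L\to0$. Then $g_L=h_L+L^2u_L^2\eta^2$ satisfies $\sup|\Ric_{g_L}|\to\sup|\Ric_h|$.
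\end{lemma}

\begin{proof}
Locally $\eta=d\theta+\alpha$, where $\alpha$ is a form on the base. With $t=L\theta$ we have $g_L=h_L+u_L^2(dt+L\alpha)^2$. The coefficients do not depend on $t$, and they converge smoothly to those of $h+dt^2$.
\end{proof}

\subsection{Resolving isolated singularities}\label{subsec-ALE}
We need three complete Ricci-flat $4$-manifolds which are asymptotic to a flat cone $\R^4/\Gamma$. In each case the metric differs from the flat one by $O(r^{-4})$, with the corresponding decay of derivatives.

\begin{enumerate}
\item The \emph{Eguchi--Hanson space} $T^*S^2$ \cite{EH}, with $\Gamma=\{\pm1\}$. Identify $\R^4$ with the quaternions, and let $\sigma_i,\sigma_j,\sigma_k$ be the standard left invariant coframe of $S^3$. The metric is
\[
(1-r^{-4})^{-1}dr^2+r^2\big((1-r^{-4})\sigma_i^2+\sigma_j^2+\sigma_k^2\big),\qquad r\geq1.
\]
It is invariant under left multiplication by $SU(2)$ and right multiplication by $e^{is}$. In particular, it is invariant under a maximal torus of $SO(4)$.
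\item Its quotient $T^*\RP$ by right multiplication by $j$, which is a free isometric involution. Here $\Gamma\cong\Z_4$, the group $SU(2)$ still acts, and $b_2=0$.
\item The Gibbons--Hawking space $A_3$ with four centres \cite{GH1}. Here $\Gamma\cong\Z_4$. This space is simply connected and has a definite intersection form of rank $3$.
\end{enumerate}
An orthogonal action of $\Z_4$ which is free on $S^3$ is generated by an orthogonal complex structure. So all cones $\R^4/\Z_4$ with an isolated singularity are isometric, if orientations are ignored.

The next lemma is a logarithmic cut-off. It is an instance of Gromov's local flexibility (see \cite{BH}).

\begin{lemma}\label{lem-flatten}
Let $p$ be an isolated singular point of a Riemannian orbifold $(X,g)$, and let $\eps>0$. There is a metric $g'$ which equals $g$ outside $B_\eps(p)$, is Euclidean near $p$ in the normal coordinates of $g$, and satisfies $|g'-g|\leq\eps$ and $|\Ric_{g'}|\leq|\Ric_g|+\eps$.
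\end{lemma}

\begin{proof}
In normal coordinates on a local cover, $g=\delta+h$ with $|\partial^jh|\leq Cr^{2-j}$ for $j\leq2$. For any small symmetric tensor $v$,
\[
\Ric_{\delta+v}=\mathcal Lv+O\big(|v||\partial^2v|+|\partial v|^2\big),
\]
where $\mathcal Lv$ is linear in $\partial^2v$ with constant coefficients. Fix a smooth function $\zeta:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For large $T$ put $\zeta_T=\zeta(-T^{-1}\log r)$. Then $r|\partial\zeta_T|+r^2|\partial^2\zeta_T|\leq C/T$. The metric $g'=\delta+\zeta_Th$ is invariant under the local group, and it equals $g$ for $r\geq e^{-T}$. For $r\leq e^{-T}$ we have
\[
\Ric_{g'}=\zeta_T\mathcal Lh+O(T^{-1}+r^2)=\zeta_T\Ric_g+O(T^{-1}+r^2).
\]
It remains to take $T$ large.
\end{proof}

\begin{lemma}\label{lem-resolve}
Let $p$ be an isolated interior singular point of a compact Riemannian $4$-orbifold. Let $Y$ be one of the three spaces above, and fix a linear isometry between the tangent cone at $p$ and the asymptotic cone of $Y$. Given $\eps>0$, we can replace a neighbourhood of $p$ by a large compact piece of $Y$, using this isometry, in such a way that the metric is unchanged outside $B_\eps(p)$ and each of $\sup|\Ric|$, $\diam$ and $\vol$ increases by at most $\eps$.
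\end{lemma}

\begin{proof}
By Lemma \ref{lem-flatten} we may assume that the metric is flat on $B_{3\rho}(p)$, where $\rho$ is as small as we like. As $s\to0$, the metrics $s^2g_Y$ converge smoothly to the flat metric on $\{\rho\leq r\leq2\rho\}$. Interpolate there with a fixed cut-off function. The Ricci curvature of the new piece tends to zero as $s\to0$. Its diameter is $O(\rho)$ and its volume is $O(\rho^4)$.
\end{proof}

We call this operation \emph{resolving $p$ by $Y$}. Two comments will be needed when $Y=T^*S^2$. Composing the identification with a reflection changes the sign of the self-intersection $\pm2$ of the new sphere, so we may prescribe this sign. Also, a circle action that is linear near $p$ extends smoothly over $Y$ once we compose the identification with a suitable element of $SO(4)$, because every circle is conjugate into a maximal torus.

\subsection{Topology of $4$-manifolds}
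By Freedman's theorem \cite{Fr}, closed simply connected smooth $4$-manifolds with isomorphic intersection forms are homeomorphic. An indefinite unimodular form is determined by its rank, signature and parity. A definite one of rank at most $4$ is diagonal. A closed smooth spin $4$-manifold has $\tau\in16\Z$ by Rokhlin's theorem. If $\tau\neq0$, it also has $b_2\geq\frac54|\tau|+2$ by the theorems of Donaldson and Furuta \cite{Fu}. We need three further results.

\begin{theorem}[\cite{Gl,Wa}]\label{thm-gluck}
Up to isotopy and composition with diffeomorphisms that extend over $S^2\times D^2$, every diffeomorphism of $S^2\times S^1$ is either the identity or the Gluck twist $(x,\theta)\mapsto(R_\theta x,\theta)$, where $R_\theta$ is rotation by $\theta$ about an axis. Thus a union of two copies of $S^2\times D^2$ along their boundaries is $S^2\times S^2$ or $\CP\#\CPb$. These two manifolds become diffeomorphic after connected sum with any closed simply connected non-spin $4$-manifold.
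\end{theorem}

\begin{theorem}[\cite{Ze,Go}]\label{thm-twist}
Let $H$ be the $k$-fold cyclic cover of $S^3$ branched along a knot. Let $f$ be the canonical generator of the deck group, and let $H^\circ$ be the complement of an invariant open ball around a branch point. The mapping torus of $f|_{H^\circ}$ is the exterior of a smooth $2$-knot in $S^4$, the $k$-twist spin of the given knot. The Gluck twist along this $2$-knot also yields the standard $S^4$.
\end{theorem}

\begin{theorem}[\cite{Fi,Pao}, with the Poincar\'e conjecture]\label{thm-circle}
A closed simply connected $4$-manifold with a non-trivial smooth circle action is diffeomorphic to a connected sum of copies of $S^4$, $\CP$, $\CPb$ and $S^2\times S^2$.
\end{theorem}

\subsection{Almost parallel sections}
The following standard estimate is the source of the $\hat A$-genus bound \cite{Ga,Be}. Norms are taken with respect to the normalized volume measure.

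\begin{lemma}\label{lem-parallel}
For each $\ell$ there is $\eps_0>0$ with the following property. Let $M$ be a closed Riemannian $4$-manifold with $\Ric\geq-1$ and $\diam\leq1$. Let $E$ be a Euclidean or Hermitian bundle of rank $\ell$ over $M$ with a metric connection. If $\|\nabla s\|_2\leq\eps_0\|s\|_2$ for all $s$ in a linear space of sections, then that space has dimension at most $\ell$.
\end{lemma}

\begin{proof}
Otherwise the space contains $L^2$-orthonormal sections $s_0,\dots,s_\ell$. The function $f_{ij}=\langle s_i,s_j\rangle$ has mean $\delta_{ij}$, and $\|\nabla f_{ij}\|_1\leq2\eps_0$. The $L^1$ Poincar\'e inequality \cite{Bu} gives $\|f_{ij}-\delta_{ij}\|_1\leq C\eps_0$ with a universal $C$. If $\eps_0$ is small, the matrix $(f_{ij})$ is therefore invertible at some point. This is impossible in a fibre of dimension $\ell$.
\end{proof}

\section{Almost Ricci-flat metrics on spheres}\label{sec-sphere}

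The threefold cyclic cover of $S^3$ branched along the figure-eight knot is the Hantzsche--Wendt manifold $H$. It has a flat metric for which the deck transformation $f$ is an isometry, and $\orb=H/\langle f\rangle$; see \cite{Du,Zi}. The fixed set of $f$ is a closed geodesic, around which $f$ rotates by $2\pi/3$. Consider the closed flat $4$-manifolds
\[
X_L=(H\times\R)\big/\big((y,t)\sim(f(y),\,t+2\pi L/3)\big).
\]
They converge to $\orb$ as $L\to0$.

\begin{proposition}\label{prop-S4}
Fix a small $\rho>0$. For all small $L$ there is a metric $g_L$ on $S^4$ with the following properties.
\begin{enumerate}
\item $(S^4,g_L)$ is obtained from $X_L$ by replacing the part over a ball of radius $2\rho$ in $\orb$ with a piece of diameter at most $C\rho$ and volume at most $CL$.
\item For every $i\geq0$ we have $\sup|\nabla^i\Ric_{g_L}|\to0$ as $L\to0$.
\item Translation in $t$ defines an isometric action of $\R/2\pi L\Z$ with exactly two fixed points. All other isotropy groups have order $1$ or $3$.
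\end{enumerate}
\end{proposition}

\begin{proof}
Let $p$ be a fixed point of $f$. Identify the ball of radius $3\rho$ around $p$ with $B^3(3\rho)$, in such a way that $f$ becomes $\varphi\mapsto\varphi+2\pi/3$. The corresponding region of $X_L$ is the quotient of $B^3(3\rho)\times\R$ by the screw motion \eqref{eq-screw}. So its subset $\{\rho\leq r\leq2\rho\}$ is identified with the subset $\{\rho\leq r\leq2\rho\}$ of the Kerr space with the same $L$.

Remove $\{r<\rho\}$ from $X_L$, and glue in the Kerr region $\{r\leq2\rho\}\cong S^2\times D^2$ along this common subset. Let $g_0=|dx|^2+dt^2$, let $g^K$ be the metric \eqref{eq-kerr}, and set
\[
g_L=g_0+\zeta(r)(g^K-g_0)\qquad\text{on }\{\rho\leq r\leq2\rho\}.
\]
Here $\zeta$ is a fixed cut-off function equal to $1$ near $r=\rho$ and to $0$ near $r=2\rho$. This tensor is invariant under translation in $t$ and in $\varphi$, so it descends to the quotient. Extend it by $g^K$ on the inside and by the flat metric on the outside.

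The Ricci tensor of $g_L$ vanishes off the gluing region. On the gluing region, the coefficients of \eqref{eq-kerr} do not depend on $t$, depend smoothly on $(m,a)$, and reduce to those of $g_0$ at $m=a=0$. Since $m$ and $a$ are proportional to $L$, we get $g_L-g_0=O(L)$ in every $C^i$ norm. This proves (2), and (1) follows from \eqref{eq-size}.

For (3), note that translation by $2\pi L$ acts trivially on $X_L$, because $f^3=\mathrm{id}$. The isotropy group has order $3$ over the knot and is trivial elsewhere. On the Kerr space, the circle rotates $\R^2$ with weight $\kappa L=3$ and rotates $S^2$ with weight $-\Omega L=-1$. Its fixed points are the two poles of $\{0\}\times S^2$, and the other isotropy groups have order $1$ or $3$.

It remains to identify the manifold. It is the union of the mapping torus of $f|_{H^\circ}$ and $S^2\times D^2$ along their boundaries. By Theorem \ref{thm-gluck} there are at most two such unions, and they differ by a Gluck twist. By Theorem \ref{thm-twist} both are the standard $S^4$.
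\end{proof}

\begin{remark}
The last step can also be seen directly. We have $\pi_1(X_L)=\pi_1(H)\rtimes_f\langle\gamma\rangle$, where $\gamma$ is the circle through $p$. The quotient by the regular fibre $\gamma^3$ is $\pi_1^{orb}(\orb)$, in which $\gamma$ becomes a meridian of the knot. Surgery on $\gamma$ therefore leaves the group $\pi_1(S^3)=1$. The resulting manifold has $\chi=2$ and a circle action, so it is $S^4$ by Theorem \ref{thm-circle}.
\end{remark}

Higher dimensions follow from Anderson's surgery \cite{An}, which we recall in the proof.

\begin{proof}[Proof of Theorem \ref{thm-sphere}]
In dimensions two and three the Ricci tensor controls the sectional curvature. So $S^2$ and $S^3$ are excluded by Gromov's theorem.

For $n\geq4$ we argue by induction on $n$, and we require in addition that $g$ be flat on some open set. For $n=4$, Proposition \ref{prop-S4}(1) gives $d_{GH}((S^4,g_L),\orb)\leq C(\rho+L)$. Choose first $\rho$ and then $L$ small.

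Suppose that $g$ is such a metric on $S^d$ for the constant $\eps/2$. Choose a flat ball $B^d(3\rho)$ in $(S^d,g)$, and give $S^d\times S^1$ the metric $g+L^2d\theta^2$. Replace $B^d(2\rho)\times S^1$ by the region $\{r\leq2\rho\}$ of \eqref{eq-schw}, with $U$ changed to $1-\zeta(r)(r_0/r)^{d-2}$ and $\zeta$ as above. The new piece is Ricci-flat for $r\leq\rho$. For $\rho\leq r\leq2\rho$, its metric converges smoothly to a flat one as $L\to0$, in the coordinates $(x,L\theta)$. The new manifold is
\[
(D^d\times S^1)\cup(S^{d-1}\times D^2)=\partial(D^d\times D^2)=S^{d+1}.
\]
It is flat for $2\rho<r<3\rho$, and its Gromov--Hausdorff distance from $(S^d,g)$ is at most $C(\rho+L)$. Once more, choose $\rho$ and then $L$ small.
\end{proof}

\section{Surgery on collapsing $4$-manifolds}\label{sec-caps}

A \emph{flat tube} of radius $\rho$ is an isometric copy of $(B^3(\rho)\times S^1,\ |dx|^2+L^2d\theta^2)$.

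\begin{definition}
A \emph{collapsing family} on a closed $4$-manifold is a family of metrics $g_L$, defined for all small $L>0$, such that
\begin{equation}\label{eq-family}
\sup_L\sup|\Ric_{g_L}|<\infty,\qquad\sup_L\diam(g_L)<\infty,\qquad\lim_{L\to0}\vol(g_L)=0,
\end{equation}
and such that each $g_L$ contains a flat tube whose radius does not depend on $L$.

A \emph{cap} is a compact $4$-manifold $W$ with metrics $g_L$ satisfying \eqref{eq-family}, and with a collar $\{\frac12\leq r\leq1\}\times S^1$ of $\partial W=\{r=1\}\times S^1$ on which $g_L=|dx|^2+L^2d\theta^2$. Its \emph{closure} is the manifold $\widehat W=W\cup_{S^2\times S^1}(B^3\times S^1)$.

A collapsing family or a cap is \emph{almost Ricci-flat} if $\sup|\Ric_{g_L}|\to0$ as $L\to0$.
\end{definition}

To \emph{insert} a cap is to replace a flat tube of radius $\rho$ by $(W,\rho^2g_{L/\rho})$. A flat tube contains any number of disjoint thinner tubes, and we always leave one of them unused. So inserting a cap in a collapsing family gives a collapsing family. It is almost Ricci-flat if the original family and the cap both are. By reflecting $x$, we may insert a cap with either orientation.

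We have three families to start from.
\begin{enumerate}
\item On $S^3\times S^1$, take $h+L^2d\theta^2$, where $h$ is flat on some ball. This is a collapsing family. Inserting a cap $W$ gives a collapsing family on $\widehat W$.
\item On $S^4$, Proposition \ref{prop-S4} gives an almost Ricci-flat collapsing family. A flat tube lies over any small ball in the regular part of $\orb$ away from the surgery.
\item On $K3$, resolve the sixteen singular points of $(T^3\times S^1,\ |dx|^2+L^2d\theta^2)/\{\pm1\}$ by $T^*S^2$, as in the Kummer construction, using Lemma \ref{lem-resolve} with $\eps=L$. This is an almost Ricci-flat collapsing family.
\end{enumerate}

\begin{lemma}\label{lem-insert}
If $M$ and $\widehat W$ are simply connected, then inserting $W$ in $M$ produces $M\,\#\,\widehat W\,\#\,E$, where $E$ is $S^2\times S^2$ or $\CP\#\CPb$.
\end{lemma}

\begin{proof}
An embedded circle in a simply connected $4$-manifold is isotopic to a round circle in a chart. Hence the complement of the tube in $M$ is $M\#(S^2\times D^2)$. In the same way, $W\cong\widehat W\#(S^2\times D^2)$. Now apply Theorem \ref{thm-gluck}.
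\end{proof}

The cut-off Schwarzschild metric from Section \ref{sec-sphere}, with $d=3$ and $\rho=\frac14$, is an almost Ricci-flat cap $W_S=S^2\times D^2$. Its closure is $S^4$. We now construct further caps, including some that change the signature.

\begin{proposition}\label{prop-caps}
For $c=0,1,2,3$ there is an almost Ricci-flat cap $W_c$ with closure $c\,\CPb$. On $W_0$, the rotation of the collar in $\theta$ extends to a circle action that has a fixed point with weights $(1,\pm1)$.
\end{proposition}

\begin{proof}
Choose distinct points $p_0,p_1,\dots,p_k$, in this order, on the $x_3$-axis in $B^3(\frac14)$. To each of $p_1,\dots,p_k$ assign the Taub--NUT space of charge $1$. The number $k$ and the model assigned to $p_0$ are as follows.
\[
\begin{array}{c|c|l|c}
c&k&\text{model at }p_0&\text{resolved by}\\ \hline
0&1&\text{Taub--NUT of charge }-1&\\
1&1&\text{Taub-bolt of charge }-1&\\
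2&2&\text{Taub--NUT of charge }-2&T^*S^2\\
3&4&\text{Taub--NUT of charge }-4&T^*\RP
\end{array}
\]
Let $k_a$ be the charge at $p_a$. In each case $\sum_ak_a=0$.

\emph{Step 1: the metrics.} Fix $\rho$ so that the balls $B(p_a,3\rho)$ are disjoint and lie in $B^3(\frac13)$. Let $\omega_a$ be the form $\omega$ centred at $p_a$, and consider the closed form $\sum_a\frac{k_a}{2}\omega_a$. It is exact on $\{r>\frac13\}$, because the charges sum to zero. On $B(p_a,3\rho)$ it differs from $\frac{k_a}{2}\omega_a$ by an exact form. Subtract the differentials of cut-off primitives, and average over the rotations about the $x_3$-axis. This gives a closed rotation invariant $2$-form $F$ on $B^3(1)\setminus\{p_0,\dots,p_k\}$ such that
\[
F=\tfrac{k_a}{2}\omega_a\ \text{ on }B(p_a,2\rho),\qquad F=0\ \text{ on }\{r\geq\tfrac12\}.
\]
The periods of $F$ lie in $2\pi\Z$, so $F=d\eta$ for a connection form $\eta$ on a circle bundle. The punctured balls and the shell $\{\frac12\leq r\leq1\}$ are simply connected. We may therefore identify $\eta$ with $\eta_{k_a}$ over $B(p_a,2\rho)\setminus\{p_a\}$, and with $d\theta$ over the shell.

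Each of the metrics \eqref{eq-TN} and \eqref{eq-TB} has the form $h_L+L^2u_L^2\eta^2$. On the annulus $\{\rho\leq|x-p_a|\leq2\rho\}$, we have $(h_L,u_L)\to(|dx|^2,1)$ smoothly. Define $g_L$ as follows. For $|x-p_a|\leq\rho$, use the corresponding region of the assigned model. Outside the balls $B(p_a,2\rho)$, use $|dx|^2+L^2\eta^2$. On the annuli, interpolate $(h_L,u_L)$ with a fixed cut-off function.

The inner regions are Ricci-flat. On the rest, $|\Ric_{g_L}|\to0$ uniformly by Lemma \ref{lem-bundle}. The diameter and volume are controlled by \eqref{eq-size}. For $c=2,3$, finish by resolving the singular point over $p_0$ as in the table, using Lemma \ref{lem-resolve} with $\eps=L$. We have obtained an almost Ricci-flat cap $W_c$.

\emph{Step 2: the intersection form.} Closing up the cap completes the base $B^3(1)$ to $S^3$. Write $\widehat W_c=Q\cup Y$, where $Q$ is the part over the $3$-ball $S^3\setminus B(p_0,\rho)$. Then $Q$ is a circle fibration over a ball with $k$ fixed points of the same charge. This is the manifold underlying the Gibbons--Hawking space with $k$ centres, namely the $A_{k-1}$ plumbing. So $Q$ is simply connected, and we can orient $\widehat W_c$ so that the intersection form of $Q$ is negative definite of rank $k-1$.

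For $c=0,1,2,3$, the piece $Y$ is respectively the $4$-ball, the disc bundle of Euler number $\pm1$ over $S^2$, the disc bundle of $T^*S^2$, and the disc bundle of $T^*\RP$. In each case $\pi_1(\partial Y)\to\pi_1(Y)$ is onto, so $\widehat W_c$ is simply connected. Since $\partial Y$ is a rational homology sphere, the rational intersection forms of $Q$ and $Y$ add. For $c=2$ we choose the resolution in which the new sphere has self-intersection $-2$. In all four cases, $\widehat W_c$ then has a definite form of rank $c$. For $c=1$ we reverse the orientation if necessary to make it negative.

\emph{Step 3: the diffeomorphism type.} By Theorem \ref{thm-circle}, it suffices to find a circle action on $\widehat W_c$. For $c=0,1$, use the rotation of the fibres. This also proves the last assertion of the proposition. For $c=2$, the same action extends over $T^*S^2$ by the comment following Lemma \ref{lem-resolve}.

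Let $c=3$. The rotations about the $x_3$-axis extend to $S^3$ and preserve $F$. Their lifts that preserve $\eta$ form a $2$-torus. This torus acts isometrically on the model regions, so it acts smoothly on the unresolved orbifold. In normal coordinates at the singular point $\C^2/\Z_4$, it acts as a maximal torus of $U(2)/\Z_4$. Such a torus contains the image of a circle subgroup of $SU(2)$, and $SU(2)$ acts on $T^*\RP$. This circle therefore acts on $\widehat W_3$.
\end{proof}

The next two caps have bounded Ricci curvature only.

\begin{proposition}\label{prop-bounded}
There are caps $W_4$ and $W_K$ with closures $4\,\CPb$ and $K3$.
\end{proposition}

\begin{proof}
Let $(N,\iota)$ be either $S^3\subset\R\times\R^3$ with $\iota(x_0,x')=(x_0,-x')$, or $T^3$ with $\iota=-1$. The orbifold $X=(N\times S^1)/(\iota,-1)$ is orientable. It has $4$ or $16$ singular points respectively, each modelled on $\R^4/\{\pm1\}$.

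Choose a small closed ball $D\subset N$ disjoint from $\iota D$. On the closure of $N\setminus(D\cup\iota D)$, choose an $\iota$-invariant metric $h$ with two properties. It is Euclidean in standard coordinates near the fixed points of $\iota$. It makes a collar of $\partial D$ isometric to $\{\frac12\leq r\leq1\}$, with $\partial D=\{r=1\}$.

The metric $h+L^2d\theta^2$ descends to the complement of $D\times S^1$ in $X$, and the norm of its Ricci tensor does not depend on $L$. Resolve every singular point by $T^*S^2$, with spheres of self-intersection $-2$, using Lemma \ref{lem-resolve} with $\eps=L$. The result is a cap whose closure is the resolution of $X$.

For $N=T^3$ the closure is the Kummer surface. Now let $N=S^3$. The orbifold fundamental group of $X$ is infinite dihedral, and it is generated by two involutions of $S^3\times\R$ that have fixed points. So the resolution is simply connected. Since $H^2(S^3\times S^1)=0$, its intersection form is negative definite of rank $4$. A circle of rotations of $x'$ commutes with $\iota$ and extends over the resolution. By Theorem \ref{thm-circle}, the closure is $4\,\CPb$.
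\end{proof}

We can now state the effect of these surgeries.

\begin{theorem}\label{thm-surgery}
Let $M$ be a closed oriented simply connected $4$-manifold with a collapsing family.
\begin{enumerate}
\item The manifolds $M\#(S^2\times S^2)$ and $M\#\CP\#(c+1)\CPb$, for $0\leq c\leq4$, have collapsing families.
\item If the family on $M$ is almost Ricci-flat, then so are the families on $M\#(S^2\times S^2)$ and on $M\#\CP\#(c+1)\CPb$, for $0\leq c\leq3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Insert $W_c$ and apply Lemma \ref{lem-insert}. If $c\geq1$, or if $M$ is not spin, then by Theorem \ref{thm-gluck} the two possibilities for $E$ give the same manifold. So we only have to show that both possibilities occur when $M$ is spin and $c=0$. We do this by comparing $W_0$ with $W_S$.

Each of these caps is the complement of a tube in $S^4$, so each has a unique spin structure. A circle action on a connected spin manifold lifts to the spin bundle if and only if the orbit of one frame lifts to a closed loop. At a fixed point, this means that the sum of the weights is even. The rotation in $\theta$ has a fixed point with weights $(1,\pm1)$ in $W_0$, and one with weights $(1,0)$ in $W_S$. Hence the two caps induce the two different spin structures on $S^2\times S^1$.

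The complement of the tube in $M$ is simply connected, so it too has a unique spin structure. Therefore exactly one of the two insertions is spin. That one gives $M\#(S^2\times S^2)$, and the other gives $M\#\CP\#\CPb$.
\end{proof}

\section{Topology of collapsing and almost Ricci-flat manifolds}\label{sec-class}

\begin{proof}[Proof of Theorem \ref{thm-spin}]
Both $S^4$ and $K3$ have almost Ricci-flat collapsing families. So the last statement follows from Theorem \ref{thm-surgery}(2).

(1)$\Rightarrow$(2): This is immediate.

(2)$\Rightarrow$(3): The manifold in (2) is spin, because it is simply connected and has an even form. Choose a metric on it with $\diam=1$ and $\Ric\geq-\eps$. By the Lichnerowicz formula, a harmonic spinor satisfies $\|\nabla\psi\|_2^2\leq\eps\|\psi\|_2^2$. Each half-spinor bundle has rank $2$. For small $\eps$, Lemma \ref{lem-parallel} shows that the index $-\tau/8$ of the Dirac operator has absolute value at most $2$.

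(3)$\Rightarrow$(1): By Rokhlin's theorem we may assume that $\tau=0$ or $\tau=-16$. In the second case $b_2\geq22$. Hence $M$ has the intersection form of $k(S^2\times S^2)$ or of $K3\#k(S^2\times S^2)$ for some $k\geq0$, and Freedman's theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-scalar}]
The manifold is spin and has $\tau=-16$, so every metric on it has a non-zero harmonic spinor. If $\scal\geq0$, this spinor is parallel. The metric is then hyperk\"ahler and the manifold is a $K3$ surface \cite{Hi}. This is impossible for $k\geq1$, since $b_2=22+2k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-HT}]
(2)$\Rightarrow$(3): This is immediate.

(3)$\Rightarrow$(1): The Gauss--Bonnet and signature formulas give, for every metric,
\begin{equation}\label{eq-GB}
2\chi\pm3\tau=\frac1{4\pi^2}\int\Big(2|W^\pm|^2+\frac{\scal^2}{24}-\frac{|\mathring{\Ric}|^2}{2}\Big)\geq-\frac1{8\pi^2}\int|\Ric|^2.
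\end{equation}

(1)$\Rightarrow$(2): Orient $M$ so that $\tau\leq0$. Suppose first that $M$ is not spin, and put $p=b_+$ and $q=b_-$. Condition (1) says that
\[
p\leq q\leq5p+4.
\]
The intersection form is odd, and it is indefinite or has rank at most $4$. So $M$ is homeomorphic to $p\CP\#q\CPb$. Since $0\leq q-p\leq4(p+1)$, we can write
\[
q-p=c_0+c_1+\dots+c_p,\qquad0\leq c_i\leq4.
\]
The manifold $\widehat W_{c_0}=c_0\CPb$ has a collapsing family. Applying Theorem \ref{thm-surgery}(1) with $c=c_1,\dots,c_p$ in turn gives a collapsing family on $p\CP\#q\CPb$.

Suppose now that $M$ is spin, with $\tau=-16m$. If $m=0$, then $M$ is homeomorphic to some $k(S^2\times S^2)$, which has a collapsing family. Let $m\geq1$. Condition (1) says that $\chi\geq24m$, that is, $b_2=22m+2k$ with $k\geq m-1$. So $M$ is homeomorphic to $mK3\#k(S^2\times S^2)$.

Insert $m$ copies of $W_K$ in $S^3\times S^1$, all with the same orientation. Each copy is spin, and all of them induce the same spin structure on $S^2\times S^1$. This structure comes from a spin structure on $S^1$, so it extends over the complement of the tubes in $S^3\times S^1$. The resulting manifold is therefore spin. The first insertion gives $K3$. By Lemma \ref{lem-insert}, each later one adds a summand $K3\#E$, and $E$ must be $S^2\times S^2$. Thus $mK3\#(m-1)(S^2\times S^2)$ has a collapsing family. Theorem \ref{thm-surgery}(1) supplies the remaining summands.

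In every case, a fixed rescaling of the family makes $|\Ric|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nonspin}]
If $p\leq q\leq4p$, write $q-p=c_1+\dots+c_p$ with $0\leq c_i\leq3$. Start from $S^4$ and apply Theorem \ref{thm-surgery}(2) $p$ times. This proves the second statement.

For the first statement we need two more starting points. For $k=2,4$, let $\Z_k$ be the subgroup of order $k$ of the circle in Proposition \ref{prop-S4}(3). It acts freely on $S^4$ away from the two fixed points. So $S^4/\Z_k$ has two singular points, each modelled on $\R^4/\Z_k$. Its regular part has $b_2=0$ and fundamental group $\Z_k$, generated by the link of either point.

For $k=2$, resolve both points by $T^*S^2$, with spheres of self-intersection $-2$. For $k=4$, resolve one point by $A_3$ and the other by $T^*\RP$. By van Kampen's theorem the resulting manifolds $M_2$ and $M_3$ are simply connected. Their intersection forms are definite, of ranks $2$ and $3$. So, suitably oriented, $M_c$ is homeomorphic to $c\,\CPb$ for $c=2,3$. A flat tube for $g_{kL}$ descends to a flat tube with parameter $L$. By Lemma \ref{lem-resolve}, both manifolds therefore have almost Ricci-flat collapsing families. Put also $M_0=S^4$.

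Now let $M$ be as in the theorem, oriented so that $p=b_+\leq q=b_-$. The hypotheses say that $q\leq4p+3$ and $p+q\geq2$. Hence we can write
\[
q-p=c_0+c_1+\dots+c_p,\qquad c_0\in\{0,2,3\},\quad0\leq c_i\leq3.
\]
Start from $M_{c_0}$ and apply Theorem \ref{thm-surgery}(2) with $c=c_1,\dots,c_p$. The result is almost Ricci-flat, and it is homeomorphic to $p\CP\#q\CPb$, hence to $M$.
\end{proof}

\begin{remark}\label{rem-boundary}
The Hitchin--Thorpe inequality does not imply almost Ricci-flatness in the non-spin case either. Suppose that $2\chi+3\tau=0$, and take metrics with $\diam=1$ and $\sup|\Ric|\to0$. By \eqref{eq-GB}, $\|W^+\|_2\to0$ in the normalized norm. Let $\alpha$ be a harmonic self-dual $2$-form. The Weitzenb\"ock formula and the uniform Sobolev inequality \cite{Ga,Be} give
\[
\|\nabla\alpha\|_2^2\leq C\big(\|W^+\|_2+\|\scal\|_2\big)\|\alpha\|_4^2\leq o(1)\big(\|\nabla\alpha\|_2^2+\|\alpha\|_2^2\big).
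\]
Lemma \ref{lem-parallel} then yields $b_+\leq3$. So for $p\geq4$, the manifold $p\CP\#(5p+4)\CPb$ collapses with bounded Ricci curvature and bounded diameter but is not almost Ricci-flat. We do not know the optimal constant in Theorem \ref{thm-nonspin}, and our construction does not cover $\CP$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor-higher}]
Products of almost Ricci-flat manifolds are almost Ricci-flat. By Lemma \ref{lem-bundle}, so are principal circle bundles over them.

(1) The case $n=4$ is part of Theorem \ref{thm-spin}. For $n\geq5$, repeat the inductive step in the proof of Theorem \ref{thm-sphere} with $k+1$ disjoint flat balls in $S^{n-1}$. Let $P$ be their complement. The resulting manifold is $\partial(P\times D^2)$. Since $P\times D^2$ is the boundary connected sum of $k$ copies of $S^{n-2}\times D^3$, this is the connected sum of $k$ copies of $S^2\times S^{n-2}$.

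(2) Assume that $p\leq q$. For $p\geq4$, use Theorem \ref{thm-sphere}. For $p=2$, use (1). For $p=3$, use the Hopf circle bundle over $S^2\times S^q$.

(3) Such a manifold is determined by $k=b_2$ and by whether it is spin \cite{Ba}. The spin ones are $S^5$ and the manifolds in (1). For $k\geq1$, choose $p\leq q\leq p+1$ with $p+q=k+1$. Then $p\CP\#q\CPb$ is almost Ricci-flat. Take the circle bundle over it whose Euler class $e$ generates the second cohomology of one summand. The total space is simply connected and has $H_2=\Z^k$. By the Gysin sequence it is not spin, since $w_2$ of the base is neither $0$ nor $e$ modulo $2$.
\end{proof}

\end{document}
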